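\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\add}{\operatorname{add}\nolimits}
\newcommand{\rad}{\operatorname{rad}\nolimits}
\newcommand{\GL}{\operatorname{GL}\nolimits}
\newcommand{\Mat}{\operatorname{Mat}\nolimits}
\newcommand{\La}{\Lambda}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{assumption}{Assumption}

\begin{document}
\title{Finite generation for tame selfinjective algebras}
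\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\Ext$-algebra of the simple modules over a tame
selfinjective algebra is Noetherian. When the algebra is symmetric,
the same holds for the $\Ext$-algebra of every module. The proof
also determines the possible shapes of the stable Auslander-Reiten
components of a tame selfinjective algebra. In particular, none of
them is of the form $\ZZ A_{\infty}$.
\end{abstract}

\maketitle

\section{Introduction}

Homological information can be read off from support varieties only
when cohomology is finitely generated. For group algebras, finite
generation is a classical theorem. For a general selfinjective
algebra it has to be assumed, either for the Hochschild cohomology
ring (cf.\ \cite{EHSST}) or, as in the relative theory of Bergh and
Solberg, for the $\Ext$-algebra of a single module (cf.\ \cite{BS}).
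Such assumptions can fail even for symmetric algebras (cf.\
\cite{WZ}).

One of the main uses of these assumptions is to detect wild
representation type. Rickard stated in \cite{Rickard} that modules
over a tame selfinjective algebra have complexity at most two, but
his proof contains a gap. Farnsteiner proved the statement for finite
group schemes in \cite{Farnsteiner}, and versions under more general
finite generation hypotheses were given in \cite{BS}, \cite{FW} and
\cite{BEPW}. Behind these results lies the question of how much
finite generation is forced by tameness itself. To our knowledge,
this has only been answered for particular classes of algebras, such
as Brauer graph algebras (cf.\ \cite{AG}, \cite{GSST}). The known
general theorems on tame algebras concern homogeneous modules and,
very recently, the representation dimension (cf.\ \cite{CB},
\cite{CCWX}).

In this paper, we show that tameness alone makes cohomology
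Noetherian. Let $\La$ be any tame selfinjective algebra over an
algebraically closed field, with Auslander-Reiten translation $\tau$.
Our main result, Theorem \ref{main}, states that
$$\bigoplus_{n \ge 0} \sHom_{\La}(\tau^nM,N)
\quad \text{is a Noetherian module over} \quad
\bigoplus_{n \ge 0} \sHom_{\La}(\tau^nM,M)$$
for all finitely generated modules $M$ and $N$. It follows that
$\Ext_{\La}^*(\La/\rad\La,\La/\rad\La)$ is Noetherian, and that
$\Ext_{\La}^*(M,M)$ is Noetherian for every $M$ when $\La$ is
symmetric. We also obtain rationality of the Poincar\'e series of all
modules, and the finite generation conjecture of Etingof and Ostrik
in the tame case. We do not prove that these rings are finite over
their centers; for $\Ext$-algebras this is false in general, as the
closing example shows.

The proof has two parts. In the first, we count parameters, and
deduce that a non-periodic stable Auslander-Reiten component of $\La$
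is of Euclidean type, of type $A_{\infty}^{\infty}$ or of type
$D_{\infty}$ (Theorem \ref{shape}). Thus a single component
$\ZZ A_{\infty}$ makes a selfinjective algebra wild. This extends
what was known for tame blocks of group algebras and for special
biserial algebras (cf.\ \cite{Webb}, \cite{Erdmann}, \cite{ES}). In
the second part, we use the irreducible maps of such a component as a
substitute for a ring of cohomology operators.

\section{Socles over tame algebras}

We fix an algebraically closed field $k$ and a finite dimensional
selfinjective $k$-algebra $\La$. Modules are finitely generated left
modules, and $\ell(X)$ is the length of $X$. The stable module
category is triangulated with suspension $\Sigma = \Omega^{-1}$; we
refer to \cite{ARS} and \cite{Happel} for this and for
Auslander-Reiten theory. We write
$$(X,Y) = \sHom_{\La}(X,Y), \qquad [X,Y] = \dim_k (X,Y).$$
If $S$ is simple and $Y$ has no projective summand, then
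$(S,Y) = \Hom_{\La}(S,Y)$. The Nakayama functor $\nu$ is an exact
autoequivalence, we have $\tau = \Omega^2 \nu$, and there is a
natural isomorphism
\begin{equation}\label{AR}
\Ext_{\La}^1(X,Y) \simeq D(Y, \tau X),
\end{equation}
where $D = \Hom_k(-,k)$. An indecomposable nonprojective module $X$
is called \emph{periodic} if $\tau^nX \simeq X$ for some $n \ge 1$,
and \emph{non-periodic} otherwise.

\begin{assumption}
The algebra $\La$ is \emph{tame}: for each $d$, the indecomposable
modules of dimension $d$ occur in finitely many algebraic families
with at most one parameter. This includes finite representation type.
In proofs, we take $\La$ to be basic, connected and not semisimple,
which is no loss of generality.
\end{assumption}

By Crawley-Boevey's theorem \cite[Theorem D]{CB}, all but finitely
many indecomposable modules $X$ of any given length satisfy
$\tau X \simeq X$. In particular:
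\begin{equation}\label{CB}
\text{there are only finitely many non-periodic modules of each length.}
\end{equation}
The only other property of tame algebras that we use is the following
standard one.

\begin{lemma}\label{parameters}
Let $(E_z)_{z \in Z}$ be an algebraic family of modules of dimension
$d$. If every isomorphism class meets $Z$ in a set of dimension at
most $s$, then $\dim Z \le s+d$.
\end{lemma}

\begin{proof}
A module of dimension $d$ has at most $d$ indecomposable summands.
Hence all such modules occur in a family $(E'_y)_{y \in Y}$, where
$Y$ is a possibly reducible variety of dimension at most $d$. The
constructible set $\{ (z,y) \mid E_z \simeq E'_y \}$ maps onto $Z$,
and its fibers over $Y$ have dimension at most $s$.
\end{proof}

We shall apply this through a lemma in linear algebra. Its proof
combines two known devices. One is to count orbits by means of pairs
consisting of a point and an element of its stabilizer (cf.\
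\cite{Kac}). The other is a divisibility property of generic ranks
(cf.\ \cite{IQS}, \cite{DM}).

\begin{lemma}\label{subspace}
Let $V$ be a finite dimensional vector space, $B \subseteq \End_k(V)$
a subalgebra, and $U \subseteq V$ a subspace such that the algebra
$B_U = \{ b \in B \mid bU \subseteq U \}$ is local. Suppose there is
a constant $c$ such that, for all $s$ and $t$, the subspaces of $V^t$
whose $\GL_t(B)$-orbit has dimension $s$ form a set of dimension at
most $s+ct$. Then $| \dim V - 2 \dim U | \le 4$.
\end{lemma}

\begin{proof}
Let $t$ be even, and put $n = \dim \Mat_t(B)$. Let $I$ be the variety
of pairs $(T,W)$, where $T \in \Mat_t(B)$ and $W \subseteq V^t$ is a
$T$-invariant subspace. If the orbit of $W$ has dimension $s$, then
the fiber of $I$ over $W$ has dimension $n-s$. Hence
$\dim I \le n+ct$.

Define the \emph{type} of a nilpotent operator $T$ on a space $W$ to
be the sequence $(\dim T^{i-1}W/T^iW)_{i \ge 1}$. In a space of type
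$\lambda$, the invariant subspaces of a type $\mu$ with all
$\mu_i \le \lambda_i$ form a nonempty variety of dimension
$\sum \mu_i(\lambda_i - \mu_i)$. Indeed, the embeddings of the
corresponding $k[T]$-modules form a nonempty open subset of a space
of dimension $\sum \mu_i \lambda_i$, and the automorphism group of
the source has dimension $\sum \mu_i^2$.

Put $J = \rad B_U$. Let $O \subseteq \Mat_t(J)$ be the dense open set
of those $T$ all of whose powers have maximal rank, both on $V^t$ and
on $U^t$. Denote the types of such a $T$ on these two spaces by
$\lambda$ and $\mu$. We claim that all $\lambda_i$ and $\mu_i$ are
divisible by $t$. The generic element of $\Mat_t(J)$ is
$\sum b_j \otimes Z_j$, where the $b_j$ form a basis of $J$ and the
$Z_j$ are generic $t \times t$ matrices. By Amitsur's theorem, the
$Z_j$ lie in a division subring of the matrix ring over the field of
rational functions in their entries (cf.\ \cite[Section 3.2]{Rowen}).
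The powers of the generic element act on $V^t$ and $U^t$ by matrices
over this division ring. Gaussian elimination shows that their ranks
are divisible by $t$, and the claim follows.

The pairs $(gTg^{-1}, gU^t)$, with $g \in \GL_t(B)$ and $T \in O$,
form a set of dimension
$$(n - t^2 \dim B_U) + t^2 \dim J = n - t^2.$$
The operators $gTg^{-1}$ therefore form a constructible set of
dimension at least $n - t^2 - \sum \mu_i(\lambda_i - \mu_i)$. Each of
them has a family of invariant subspaces of type $\lambda/2$, of
dimension $\sum \lambda_i^2/4$. Consequently
$$n - t^2 + \sum_i (\lambda_i/2 - \mu_i)^2 \le \dim I \le n+ct.$$
The integers $d_i = (\lambda_i - 2\mu_i)/t$ thus satisfy
$\sum d_i^2 \le 4 + 4c/t$. Since their sum is $\dim V - 2 \dim U$,
the result follows by taking $t$ large.
\end{proof}

We want to take for $V$ the socle of a universal extension by a
simple module $S$. The self-extensions of $S$ are an obstacle, and we
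remove them by working relative to a $\tau$-invariant module, in the
sense of \cite{AS}.

\begin{definition}
A simple module $S$ is \emph{good} if there is a module
$P \simeq \tau P$, possibly zero and without simple summands, such
that every nonzero element of $\Ext_{\La}^1(S,S)$ has a nonzero
pullback along some map $P \to S$.
\end{definition}

For each good $S$ we fix such a $P$, together with a map $S \to P^r$
whose components span $\Hom_{\La}(S,P)$. Put
$$H_S(X) = \operatorname{Coker} \big( (P^r,X) \to (S,X) \big), \qquad
h_S(X) = \dim_k H_S(X).$$
Thus $H_S(X)$ is $\Hom_{\La}(S,X)$ modulo the maps that factor
through $\add (P \oplus \La)$.

\begin{proposition}\label{bound}
If $S$ is good, then $|h_S(X) - h_S(\tau X)| \le 4$ for every
indecomposable nonprojective module $X \not\simeq S$.
\end{proposition}

\begin{proof}
Call an extension $0 \to Y \to E \to Z \to 0$ \emph{admissible} if
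every map $P \to Z$ lifts to $E$. By (\ref{AR}), this means that its
class annihilates the maps $Y \to \tau Z$ factoring through
$\tau P \simeq P$. It is therefore equivalent to require that every
map $Y \to P$ extends to $E$. Pullbacks and pushouts of admissible
extensions are admissible, and admissible self-extensions of $S$
split.

The admissible classes in $\Ext_{\La}^1(X,S)$ form a subspace of
dimension $h_S(\tau X)$. Let $U$ be its dual, and let
$$0 \to S \otimes U \xrightarrow{\iota} \widetilde{X} \to X \to 0$$
be the corresponding universal extension, which is admissible. Every
map $\widetilde{X} \to S$ vanishes on $S \otimes U$, so $S$ is not a
summand of $\widetilde{X}$. Moreover, every admissible class in
$\Ext_{\La}^1(\widetilde{X},S)$ is zero. Namely, it restricts to zero
on $S \otimes U$, and so comes from a class in $\Ext_{\La}^1(X,S)$.
The latter is admissible because maps $P \to X$ lift to
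$\widetilde{X}$, and hence it pulls back to zero by universality.

Put $V = H_S(\widetilde{X})$. All maps from $S$, $P$ and $\La$ to $X$
lift to $\widetilde{X}$, and this gives an exact sequence
$$U \xrightarrow{j} V \to H_S(X) \to 0.$$
Let $B$ be the image of $\End_{\La}(\widetilde{X})$ in $\End_k(V)$,
and let $R$ be the algebra of endomorphisms of $\widetilde{X}$
preserving $S \otimes U$. The kernel of $R \to \End_{\La}(X)$ has
square zero, so $R$ is local. We claim that $R$ maps onto the algebra
of pairs $(b,a) \in B \times \End_k(U)$ with $bj = ja$. If
$\tilde{b}$ induces $b$, then $\tilde{b}\iota - \iota(1 \otimes a)$
factors through $\add (P \oplus \La)$. By admissibility it equals
$b' \iota$ for an endomorphism $b'$ factoring through
$\add (P \oplus \La)$, and $\tilde{b} - b'$ is the required element
of $R$.

If $j$ is not injective, take $b=0$, and let $a$ be a projection onto
a line in the kernel of $j$. This nonzero idempotent must be the
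identity, so $V=0$ and $\dim U = 1$, and we are done. We may
therefore assume that $U \subseteq V \neq 0$. Then $B_U$ is local and
$\dim V - 2\dim U = h_S(X) - h_S(\tau X)$. It remains to verify the
last hypothesis of Lemma \ref{subspace}.

Choose a linear section $V \to \Hom_{\La}(S,\widetilde{X})$. Together
with $S \to P^r$, it assigns to each subspace $W \subseteq V^t$ an
admissible extension
$$0 \to S \otimes W \to Z_W \to E_W \to 0, \qquad
Z_W = \widetilde{X}^t \oplus (P^r \otimes W).$$
On each affine chart of each Grassmannian, the modules $E_W$ form an
algebraic family, and their dimension is at most a constant times
$t$. Suppose that $E_W \simeq E_{W'}$. Since admissible extensions of
$Z_W$ and $Z_{W'}$ by $S$ split, the isomorphism and its inverse lift
to the middle terms. The lifts are isomorphisms, because $S$ is not a
summand of these terms. Applying $H_S$, we obtain an element of
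$\GL_t(B)$ taking $W$ to $W'$. Now Lemma \ref{parameters} gives the
hypothesis.
\end{proof}

The next result shows that there are enough good simple modules to
control the length of an indecomposable module.

\begin{proposition}\label{enough}
There is a constant $c$ such that
$$\ell(X) \le c \Big( 1 + \sum_{S \ \mathrm{good}}
\big( [S,X] + [S,\Sigma X] \big) \Big)$$
for every indecomposable nonprojective module $X$.
\end{proposition}

\begin{proof}
A simple module without self-extensions is good. Let $f$ be the sum
of the primitive idempotents belonging to the other simple modules.
These are permuted by $\nu$, so $f \La f$ is selfinjective, and its
quiver has a loop at every vertex. Let $S$ be one of these simple
modules, with idempotent $e$. We claim that $S$ is good unless the
block of $f \La f$ containing $e$ has the form $k[x]/(x^n)$.

It suffices to find infinitely many nonisomorphic indecomposable
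$f \La f$-modules $R_{\lambda}$ of the same dimension, with maps
$p_{\lambda} \colon R_{\lambda} \to fS$, such that for each nonsplit
self-extension $L$ of $S$, at most one $p_{\lambda}$ lifts to $fL$.
Indeed, the modules $\La f \otimes_{f \La f} R_{\lambda}$ are then
indecomposable, nonisomorphic and of bounded dimension. By
Crawley-Boevey's theorem, two of them are nonsimple and
$\tau$-invariant, and by adjunction their sum serves as $P$.

If the block is local and has two loops, take the cyclic modules of
dimension two. A lift of $p_{\lambda}$ is then an isomorphism
$R_{\lambda} \simeq fL$. If the block is not local, we use that the
quiver of a connected selfinjective algebra is strongly connected. It
contains an oriented cycle with distinct vertices
$e = e_1, \dots, e_m$ and arrows $\beta_1, \dots, \beta_m$, where
$m \ge 2$. Choose a loop $x_i$ at each $e_i$. For $\lambda \neq 0$,
let $R_{\lambda}$ have basis vectors $a_i, b_i$ at $e_i$, with
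$$x_ia_i = b_i, \qquad \beta_i a_i = b_{i+1} \ \ (i<m), \qquad
\beta_m a_m = \lambda b_1,$$
and with all other actions of arrows on basis vectors zero. These
modules are indecomposable and nonisomorphic. Let $p_{\lambda}$ be
nonzero on $a_1$. A lift to $fL$ would kill $a_m$ and all the $b_i$,
so the radical would annihilate a generator of $fL$. This is
impossible, and the claim follows.

Let $I$ be the sum of the injective envelopes of the simple modules
that are not good. By the claim, $\End_{\La}(I)$ is a product of
algebras $k[x]/(x^n)$. Hence every map in $\add I$ is a direct sum of
maps $\theta \colon \theta^0 \to \theta^1$ from a finite list. Write
the minimal injective copresentation of $X$ as
$I^0 \oplus J^0 \to I^1 \oplus J^1$, where $I^i \in \add I$ and the
socle of $J^i$ is a sum of good simple modules. The multiplicity of
$S$ in this socle is $[S, \Sigma^i X]$.

Suppose that $\theta$ occurs in $I^0 \to I^1$ with multiplicity space
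$k^m$. The component $J^0 \to \theta^1 \otimes k^m$ lands in
$\theta^1 \otimes A$, for a subspace $A$ of dimension at most
$\dim \Hom_{\La}(J^0,\theta^1)$. The component
$\theta^0 \otimes k^m \to J^1$ vanishes on $\theta^0 \otimes A'$, for
a subspace $A'$ of codimension at most
$\dim \Hom_{\La}(\theta^0,J^1)$. If $m$ exceeds the sum of these two
numbers, then there is a line in $A'$ having a complement containing
$A$. This splits off a copy of $\theta$ from the copresentation,
which is indecomposable and must therefore equal $\theta$. The bound
follows.
\end{proof}

\section{Stable components}

We now apply these estimates to the stable Auslander-Reiten quiver.
If $N$ is indecomposable, then $(N,-)$ takes an Auslander-Reiten
triangle $\tau X \to E \to X$ to a short exact sequence, unless $X$
is $N$ or $\Sigma N$. Likewise $\ell$ is additive on all but finitely
many of these triangles. Here and below, objects of the stable
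category are represented by modules without projective summands.

\begin{proposition}\label{linear}
If $X$ is non-periodic, then $\ell(\tau^nX) = O(|n|)$.
\end{proposition}

\begin{proof}
For good $S$ we have $h_S(\tau^nX) = O(|n|)$ by Proposition
\ref{bound}. This number differs from $[S,\tau^nX]$ by at most
$r[P,\tau^nX] = r[P,X]$. The same holds for $\Sigma X$, so
Proposition \ref{enough} applies.
\end{proof}

When $\La$ is not of finite type, a stable component containing a
periodic module is a tube (cf.\ \cite{HPR}). Every other stable
component has the form $\ZZ\Delta$, for a connected locally finite
quiver $\Delta$ without oriented cycles (cf.\ \cite{Zhang}). In the
following result, the first step follows the method of \cite{HPR} and
\cite{Webb}; the point is the exclusion of $A_{\infty}$.

\begin{theorem}\label{shape}
If $\ZZ\Delta$ is a non-periodic stable component of a tame
selfinjective algebra, then $\Delta$ is Euclidean, of type
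$A_{\infty}^{\infty}$ or of type $D_{\infty}$.
\end{theorem}

\begin{proof}
For a vertex $X$ of $\Delta$, put
$a_m(X) = \sum_{n=0}^m \ell(\tau^nX)$. By additivity of length and
Proposition \ref{linear},
$$2a_m(X) - \sum_Y a_m(Y) = O(m),$$
where $Y$ runs over the neighbors of $X$, with multiplicities. On the
other hand, $a_m(X)/m$ tends to infinity by (\ref{CB}). Divide $a_m$
by its value at a fixed vertex. At each vertex, the resulting numbers
stay bounded away from zero and infinity, so a subsequence converges
pointwise to a positive additive function on $\Delta$. Such a
function does not exist on a finite Dynkin graph. Nor does it exist
on a connected graph properly containing a Euclidean one, as is seen
by pairing with the null root. Thus $\Delta$ is Euclidean,
$A_{\infty}$, $A_{\infty}^{\infty}$ or $D_{\infty}$.

Suppose $\Delta = A_{\infty}$, and let $X_n = \tau^nX_0$ be the
quasi-simple modules. For $a \le b$, let $X_{a,b}$ be the module with
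quasi-composition factors $X_a, \dots, X_b$. Then
$\tau X_{a,b} = X_{a+1,b+1}$, and for $a<b$ there are the usual
triangles
$$X_{a+1,b} \to X_{a,b} \to X_a, \qquad
X_{b+1} \to X_{a+1,b+1} \to X_{a+1,b}.$$
Let $S$ be good. Fix $b$ so small that no $X_{i,j}$ with $j \le b+1$
is $S$ or $\Sigma S$. In this range, both $[S,-]$ and $[P,-]$ are
additive over quasi-composition factors. Hence $(S,-)$ and $(P,-)$
take the two triangles to short exact sequences. The snake lemma
gives
\begin{align*}
h_S(X_{a,b}) & \ge h_S(X_{a+1,b}) + [S,X_a] - r[P,X_a], \\
h_S(X_{a+1,b+1}) & \le h_S(X_{a+1,b}) + [S,X_{b+1}].
\end{align*}
By Proposition \ref{bound}, we obtain
$$[S,X_a] \le 4 + [S,X_{b+1}] + r[P,X_0]$$
for all $a<b$. Thus $[S,X_a]$ is bounded as $a \to -\infty$. So is
$[S,\Sigma X_a]$, by the same argument in the suspended component.
Proposition \ref{enough} now bounds $\ell(X_a)$, contradicting
(\ref{CB}).
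\end{proof}

\section{Cones of irreducible maps}

Euclidean components will be handled by means of preprojective
algebras. For the other two types, we show in this section that the
cones of certain arbitrarily long paths stay within a fixed tube. We
start with three general facts.

First, consider a triangle
\begin{equation}\label{square}
X \xrightarrow{\binom{f}{f'}} Y \oplus Y'
\xrightarrow{(g \ g')} Z \to \Sigma X.
\end{equation}
By the octahedral axiom, $f$ and $g'$ have the same cone $C$, and the
map $Y \to C$ is the composite of $g$ and the map $Z \to C$.

Next, let $f$ be an irreducible map between indecomposable
nonprojective modules. We always denote its triangle by
\begin{equation}\label{cone}
X \xrightarrow{f} X' \xrightarrow{u} C \xrightarrow{v} \Sigma X.
\end{equation}
It is well known that $C$ is indecomposable, and that
\begin{equation}\label{dichotomy}
\text{if $r \colon Y \to C$ satisfies $vr \neq 0$, then $u$ factors
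through $r$.}
\end{equation}
Indeed, $f$ factors through the pullback $E$ of (\ref{cone}) along
$r$. As $X \to E$ does not split, the map $E \to X'$ is a split
epimorphism.

The third fact is essentially due to Igusa and Todorov (cf.\
\cite{IT}). Recall that a path $X_0 \to \cdots \to X_n$ of
irreducible maps is \emph{sectional} if $\tau X_{i+2} \not\simeq X_i$
for all $i$.

\begin{lemma}\label{sectional}
If the composite of a sectional path of indecomposable nonprojective
modules $X_0 \to \cdots \to X_n$ factors through $Y$, in the module
category or stably, then some $X_i$ is a summand of $Y$.
\end{lemma}

\begin{proof}
After adding a projective module to $Y$, we may work in the module
category. Suppose no $X_i$ is a summand of $Y$, and denote the maps
by $f_i$ and their composites by $c_i \colon X_0 \to X_i$. We show by
induction that $c_n \neq qs + gh$ whenever $qs$ is a factorization
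through $Y$ and $(f_n \ g)$ is minimal right almost split. For $n=0$
we allow any radical map $g$, and the assertion is clear. If
$c_n = qs+gh$ with $n \ge 1$, write $q = f_nq_1 + gq_2$. By exactness
of the almost split sequence, $c_{n-1} - q_1s$ factors through an
irreducible map $g' \colon \tau X_n \to X_{n-1}$. For $n \ge 2$,
sectionality allows us to complete $(f_{n-1} \ g')$ to a minimal
right almost split map. This contradicts the induction hypothesis.
\end{proof}

\begin{assumption}
For the rest of this section, $\Gamma$ is a stable component of the
form $\ZZ A_{\infty}^{\infty}$ or $\ZZ D_{\infty}$.
\end{assumption}

We arrange $\Gamma$ as a grid of modules $M_{i,j}$, for
$i,j \in \ZZ$, with $\tau M_{i,j} = M_{i-1,j-1}$ and with triangles
\begin{equation}\label{grid}
M_{i,j} \to M_{i+1,j} \oplus M_{i,j+1} \to M_{i+1,j+1}
\to \Sigma M_{i,j}.
\end{equation}
For $A_{\infty}^{\infty}$, these are the indecomposable modules and
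the Auslander-Reiten triangles. For $D_{\infty}$ we unfold the
component: $M_{i,i}$ is the sum of two modules at the tips of the
fork, and for $i \neq j$ the module $M_{i,j} = M_{j,i}$ is
indecomposable, at distance $|i-j|$ from the tips. Then (\ref{grid})
is an Auslander-Reiten triangle for $i \neq j$, and a sum of two such
for $i=j$. A given indecomposable module occurs at most twice in the
grid. Hence $\ell$, and each function $[N,-]$, is additive on all but
finitely many squares.

A \emph{map in column $i$} is any irreducible map
$M_{i,j} \to M_{i+1,j}$ between indecomposable modules. We call it
\emph{outward} if $i>j$. By completing it to Auslander-Reiten
triangles, we can \emph{transport} an outward map to any other row
$j<i$. By (\ref{square}), this does not change its cone. The same
applies among the rows $j>i+1$.

\begin{lemma}\label{periodic}
The cone $C$ of a map $f$ in any column is periodic.
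\end{lemma}

\begin{proof}
Suppose not. Then $\Sigma^mC$ is simple for only finitely many $m$.
As a map of modules, $\Sigma^mf$ is irreducible, and so either
injective or surjective. Suppose it is injective and that its
cokernel $\Sigma^mC$ is not simple. The surjection $\Sigma^m u$ does
not factor stably through a simple module, since any such map has its
image in the radical. By (\ref{dichotomy}), every map from a simple
module to $\Sigma^mC$ lifts along $\Sigma^m u$. Hence $\Sigma^{m+1}f$
is injective on the socle, and so injective.

Thus the maps $\Sigma^mf$ are eventually all injective or eventually
all surjective. By (\ref{CB}), the difference
$\ell(\tau^{-n}X') - \ell(\tau^{-n}X)$ then tends to $\infty$ or to
$-\infty$. Additivity gives
$$\ell(M_{i,j}) = \ell(M_{i,0}) + \ell(M_{0,j}) + O(1),$$
so $\ell(M_{n+1,0}) - \ell(M_{n,0})$ also tends to $\infty$ or to
$-\infty$. But the same formula and Proposition \ref{linear} give
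$0 \le \ell(M_{n,0}) = O(n)$, a contradiction.
\end{proof}

Outward maps need not become injective far out in the grid. The
following lemma shows that only periodic simple modules can be
responsible for this.

\begin{lemma}\label{injective}
Let $S$ be a non-periodic simple module. For $i \gg 0$, the map
$(S,f)$ is injective for every outward map $f$ in column $i$.
\end{lemma}

\begin{proof}
Choose $i_0 \ge 2$ such that $\ell$ and $[S,-]$ are additive on the
squares (\ref{grid}) with $i \ge i_0$. In these columns, transport
preserves the kernel of $(S,f)$. If the lemma fails, we therefore
obtain a sectional path
$$Y_{i_0} \to Y_{i_0+1} \to \cdots, \qquad Y_i = M_{i,0},$$
such that infinitely many of the maps $(S,Y_i) \to (S,Y_{i+1})$ are
not injective. The kernels of the maps $(S,Y_{i_0}) \to (S,Y_i)$
stabilize. Hence for some $b$ there is an element
$\sigma \in (S,Y_b)$ which maps to zero in $(S,Y_{b+1})$ and does not
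come from $(S,Y_{i_0})$. Let $a$ be minimal such that $\sigma$ comes
from $(S,Y_a)$, so that $i_0 < a \le b$.

For $a \le i \le b$, the composite $Y_i \to Y_{b+1}$ is not
injective. Lemma \ref{sectional}, applied to its image, gives
$\ell(Y_{i'}) < \ell(Y_i)$ for some $i'$ with $i < i' \le b+1$. By
descending induction,
\begin{equation}\label{minimum}
\ell(Y_{b+1}) < \ell(Y_i) \qquad \text{for } a \le i \le b.
\end{equation}

The map $(S,Y_{a-1}) \to (S,Y_b)$ is not surjective, and
$\tau^{-1}Y_{i-1} = M_{i,1}$. By (\ref{AR}), there is a nonsplit
exact sequence
$$0 \to S \to E \xrightarrow{q} M_{b+1,1} \to 0$$
such that the composite of the translated path
$M_{a,1} \to \cdots \to M_{b+1,1}$ factors through $q$. By Lemma
\ref{sectional}, some $M_{i,1}$ on this path is a summand of $E$.
Here $i \neq b+1$, since otherwise $E \simeq S \oplus M_{b+1,1}$ and
the sequence would split. The difference $\ell(M_{i,1}) - \ell(Y_i)$
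is constant along the path, so (\ref{minimum}) forces
$E \simeq M_{i,1}$.

Now apply $\tau^{-n}$. By Lemma \ref{periodic}, the lengths of the
modules on the resulting path differ by amounts bounded independently
of $n$. The source and target of $\tau^{-n}q$ lie on this path, and
by Lemma \ref{sectional} so does a summand of its image. Hence its
kernel and cokernel have bounded length, and so has its cone
$\tau^{-n}\Sigma S$. This contradicts (\ref{CB}).
\end{proof}

We can now describe the cone of a single outward map. For the first
assertion, compare Krause's results on kernels of irreducible maps in
\cite{Krause}.

\begin{lemma}\label{mouth}
Let $f$ be an outward map, with triangle \emph{(\ref{cone})}. Then
$C$ is quasi-simple in a tube, and $vr=0$ for every noninvertible map
$r \colon \tau^aC \to C$.
\end{lemma}

\begin{proof}
Transport the maps $\tau^{-n}f$, for $n \ge 0$, to the row of $f$. On
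the resulting path the lengths are unbounded, and hence so is $[S,-]$
for some simple module $S$. Thus $(S,\tau^{-n}C) \neq 0$ for some
$n$, and therefore for infinitely many $n \ge 0$.

This $S$ is non-periodic. Otherwise, let $Q$ be the sum of its
$\tau$-orbit. Then $[Q,M_{i,j}] = \varphi(i-j)$ for a nonnegative
function $\varphi$ on $\ZZ$ with
$2\varphi(m) = \varphi(m-1) + \varphi(m+1)$, and such a function is
constant.

By Lemma \ref{injective} for the component $\Sigma\Gamma$, the map
$(S,\tau^{-n}u)$ is surjective for $n \gg 0$. Using
(\ref{dichotomy}), we conclude:
\begin{equation}\label{onto}
\text{if $r \colon Y \to C$ and $vr \neq 0$, then $(S,\tau^{-n}r)$ is
surjective for $n \gg 0$.}
\end{equation}

By Lemma \ref{periodic}, $C$ lies in a tube, on which $[S,-]$ is
additive. Let $d>0$ be the sum of the values of $[S,-]$ on the
quasi-simple modules of this tube. If $C$ has quasi-length $l>1$,
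take an irreducible map $r \colon Y \to C$ with $Y$ of quasi-length
$l-1$. It does not factor through the non-periodic module $X'$, so
$vr \neq 0$. Summing dimensions in (\ref{onto}) over a period gives
$(l-1)d \ge ld$, which is absurd.

Finally, suppose $r \colon \tau^aC \to C$ is noninvertible and
$vr \neq 0$. The composite
$r \circ \tau^ar \circ \cdots \circ \tau^{ma}r$ vanishes for large
$m$, since only finitely many modules are involved. By (\ref{onto}),
we get $(S,\tau^{-n}C)=0$ for $n \gg 0$, a contradiction.
\end{proof}

To pass from single maps to paths, we need some elementary properties
of tubes. By a \emph{ray map} we mean an irreducible map
$\iota \colon Z \to Z^+$ in a tube which increases the quasi-length.

\begin{lemma}\label{tube}
A ray map in a tube $\T$ lies in a triangle
$$\Omega Q \xrightarrow{\omega} Z \xrightarrow{\iota} Z^+
\xrightarrow{q} Q,$$
where $Q \in \T$ is quasi-simple and $q$ is the composite of a
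sectional path of decreasing quasi-lengths. Moreover, the following
hold.
\begin{itemize}
\item[(i)] Every map from $Z$ to a module without summands in $\T$
extends along $\iota$.
\item[(ii)] Let $s \colon Y \to Q$ be a map with $Y \in \T$. It lifts
along $q$ if the quasi-length of $Y$ is at least that of $Z^+$, and
also if $Y$ is quasi-simple and $s$ is not invertible.
\end{itemize}
\end{lemma}

\begin{proof}
If $Z$ is quasi-simple, take the Auslander-Reiten triangle.
Otherwise, this triangle has the form
$$Z \xrightarrow{\binom{\iota}{\pi}} Z^+ \oplus Z^-
\xrightarrow{(\pi' \ \iota')} \tau^{-1}Z.$$
By induction the lemma holds for the ray map $\iota'$, with some
$q'$, and by (\ref{square}) we can take $q = q'\pi'$. A map as in (i)
has the form $g_1\iota + g_2\pi$, where $g_2$ extends along $\iota'$,
and $\iota'\pi = -\pi'\iota$. In (ii) we have $s = q's'$, where $s'$
is not invertible because of the quasi-lengths. Thus
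$s' = \pi's_1 + \iota's_2$, and $s = qs_1$.
\end{proof}

\begin{proposition}\label{paths}
Let $X_0 \to \cdots \to X_m$ be outward maps whose cones all lie in
the same tube $\T$. Then the cone of their composite belongs to
$\add \T$.
\end{proposition}

\begin{proof}
Let $f$ be an outward map with triangle (\ref{cone}) and $C \in \T$.
We claim that $vr\iota = 0$ for every ray map
$\iota \colon Z \to Z^+$ in $\T$ and every $r \colon Z^+ \to C$. If
$Z$ is quasi-simple, this is Lemma \ref{mouth}. Otherwise, choose a
ray map $\iota_0 \colon Z_0 \to Z$, with cone map
$q_0 \colon Z \to Q_0$. By induction on the quasi-length,
$r\iota\iota_0 = ug$ for some $g \colon Z_0 \to X'$. By Lemma
\ref{tube}(i), $g$ extends to a map $\tilde{g}$ on $Z^+$. Replacing
$r$ by $r - u\tilde{g}$, we may assume that $r\iota\iota_0 = 0$. Then
$r\iota = sq_0$ for some $s \colon Q_0 \to C$. If $s$ were
invertible, then $q_0$ would factor through $Z^+$, contrary to Lemma
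\ref{sectional}. Hence $vs = 0$ by Lemma \ref{mouth}, and the claim
follows.

Apply the claim to $\tau f$, and dualize by means of (\ref{AR}). The
result is that
\begin{equation}\label{killed}
\iota \circ w \circ \Omega v = 0
\end{equation}
for every ray map $\iota \colon Z \to Z^+$ in $\T$ and every
$w \colon X \to Z$.

We now use induction on $m$. Let $f$ be the last map, and let
$\bigoplus Z_i$, with $Z_i \in \T$, be the cone of $X_0 \to X_{m-1}$.
By the octahedral axiom, the cone of $X_0 \to X_m$ is the cone of a
map $\Omega C \to \bigoplus Z_i$ with components
$w_i \circ \Omega v$. Choose a triangle as in Lemma \ref{tube} for
each $Z_i$. By (\ref{killed}), the components have the form
$\omega_i \circ \Omega s_i$, with $s_i \colon C \to Q_i$. By Lemma
\ref{tube}(ii), such a component vanishes unless $s_i$ is invertible.
If they all vanish, the cone is $C \oplus \bigoplus Z_i$.

Otherwise, identify $Q_i$ with $C$ whenever $s_i$ is invertible, and
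let $Z_1$ have maximal quasi-length among the corresponding summands.
For these $i$, the map $q_1$ lifts along $q_i$ by Lemma
\ref{tube}(ii), so $\omega_i$ factors through $\omega_1$. After an
automorphism of $\bigoplus Z_i$, only the component $\omega_1$
remains, and the cone is $Z_1^+ \oplus \bigoplus_{i \neq 1} Z_i$.
\end{proof}

Different irreducible maps between the same two modules can have
cones in different tubes. The maps in the grid must therefore be
chosen with some care.

\begin{lemma}\label{choice}
There are tubes $\T$ and $\T'$, and maps
$$x \colon M_{i,j} \to M_{i+1,j}, \qquad
y \colon M_{i,j} \to M_{i,j+1},$$
such that \emph{(\ref{grid})} is given by $\binom{x}{y}$ and
$(y \ {-x})$, the cone of $x$ lies in $\T$ when $i \le -2$, and the
cone of $y$ lies in $\T'$ when $j \le -2$.
\end{lemma}

\begin{proof}
The modules with $i+j \in \{ -1,0 \}$ form a section of $\Gamma$. By
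successively completing triangles, any choice of irreducible maps on
this section extends to a choice on $\Gamma$ for which all meshes are
Auslander-Reiten triangles. The section has one map in each column.
Choose the one in column $-2$ arbitrarily, and let $\T$ be the tube
containing its cone. In column $-2-n$, use a transport of its image
under $\tau^n$. For $A_{\infty}^{\infty}$, treat the rows $j \le -2$
in the same way. Choose the remaining maps of the section
arbitrarily.

For $D_{\infty}$, this defines the maps on the half $i \le j$ of the
grid. On the other half we use their mirror images, except that the
maps $\alpha$ leaving $M_{n,n}$ and $\beta$ entering $M_{n,n}$ are
replaced by $\alpha\theta_n^{-1}$ and $\theta_n\beta$. Here
$\theta_n$ multiplies the two summands of $M_{n,n}$ by nonzero
scalars $c_n \neq d_n$, chosen so that $c_{n+1} = -d_n$ and
$d_{n+1} = -c_n$. The triangles off the diagonal change only by
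isomorphisms. On the diagonal, the middle term is
$M_{n,n+1} \otimes k^2$, and the basis $(1,c_n^{-1}), (1,d_n^{-1})$
of $k^2$ decomposes the square into the two Auslander-Reiten
triangles. In this case $\T' = \T$.

In both cases, we finally multiply $y$ by $(-1)^i$ to make the
squares commute. By (\ref{square}), the cone of $x$ depends only on
$i$, and that of $y$ only on $j$.
\end{proof}

The outcome of this section is the following criterion for
divisibility, in which $x$, $y$, $\T$ and $\T'$ are as in Lemma
\ref{choice}.

\begin{corollary}\label{divisible}
Suppose that $i+m$ and $j+m$ are negative, where $m \ge 0$. Let
$g \colon M_{i,j} \to N$ be a map such that $gw=0$ for all maps $w$
from modules in $\Omega\T \cup \Omega\T'$ to $M_{i,j}$. Then $g$
factors through $(yx)^m \colon M_{i,j} \to M_{i+m,j+m}$.
\end{corollary}

\begin{proof}
Since (\ref{grid}) is a triangle, two maps from $M_{a+1,b}$ and
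$M_{a,b+1}$ to $N$ which agree on $M_{a,b}$ extend to $M_{a+1,b+1}$.
Hence compatible maps on the first row and first column of a
rectangle extend to the whole rectangle.

Choose $s \ge 0$ with $j-s<i$. By Proposition \ref{paths}, the cone
of $x^m \colon M_{i,j-s} \to M_{i+m,j-s}$ belongs to $\add \T$. The
hypothesis therefore implies that $gy^s$ extends along this map.
Filling in the rectangle, we see that $g$ extends along $x^m$ in row
$j$. By symmetry, it also extends along $y^m$. Filling in once more
gives the result.
\end{proof}

\section{Finite generation}

We need one more ingredient, a chain condition on tubes. Its proof
imitates that of Hilbert's basis theorem.

\begin{lemma}\label{acc}
Let $\T$ be a tube, and let $f_s \colon Y_s \to N$, for $s \ge 0$, be
maps such that $Y_s$ has no summand in $\T$ and $f_s$ factors through
$f_{s+1}$. Denote the image of $(-,f_s)$ by $F_s$. Then there is an
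$s_0$ such that $F_s(Z) = F_{s_0}(Z)$ for all $s \ge s_0$ and all
$Z \in \T$.
\end{lemma}

\begin{proof}
For each $Z \in \T$, fix a triangle
$Z_0 \xrightarrow{\iota} Z \xrightarrow{q} Q$ as in Lemma \ref{tube},
where $Z_0 = 0$ and $q=1$ if $Z$ is quasi-simple. Put
$$L_s(Z) = \{ g \in (Q,N) \mid gq \in F_s(Z) \}.$$
For fixed $Q$, these subspaces increase with $s$, and by Lemma
\ref{tube}(ii) they also increase with the quasi-length of $Z$. They
attain their maximum for some $s$ and some quasi-length, and only
finitely many smaller quasi-lengths remain. As there are finitely
many $Q$, there is an $s_0$ with $L_s(Z) = L_{s_0}(Z)$ for all
$s \ge s_0$ and all $Z$.

Let $h \in F_s(Z)$, where $s \ge s_0$. By induction on the
quasi-length, $h\iota = f_{s_0}w$ for some $w$. By Lemma
\ref{tube}(i), we have $w = \tilde{w}\iota$. Then
$h - f_{s_0}\tilde{w} = gq$ with $g \in L_s(Z) = L_{s_0}(Z)$, and so
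$h \in F_{s_0}(Z)$.
\end{proof}

For modules $M$ and $N$, put
$$A(M,N) = \bigoplus_{n \ge 0} \sHom_{\La}(\tau^nM,N), \qquad
A(M) = A(M,M).$$
The rule $g \cdot f = g \circ \tau^n f$, for $g$ of degree $n$, makes
$A(M)$ a graded algebra and $A(M,N)$ a graded right $A(M)$-module. We
are now ready for the main result.

\begin{theorem}\label{main}
Let $\La$ be a tame selfinjective algebra. Then $A(M,N)$ is a
Noetherian right $A(M)$-module for all $\La$-modules $M$ and $N$.
\end{theorem}

\begin{proof}
Since $A(M) \times A(M')$ is a subalgebra of $A(M \oplus M')$, we may
assume that $M$ is indecomposable and nonprojective. If $M$ is
periodic, then $A(M,N)$ is finitely generated over the polynomial
ring generated by an isomorphism $\tau^pM \simeq M$. We therefore
assume that $M$ is non-periodic.

It suffices to show that every graded submodule $B \subseteq A(M,N)$
is finitely generated. Let $f_s \colon Y_s \to N$ be a map whose
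components are bases of $B_0, \dots, B_s$, and let $F_s$ be the image
of $(-,f_s)$. For $n \ge s$, the space $F_s(\tau^nM)$ is the degree
$n$ part of the submodule generated by $B_0, \dots, B_s$. Thus we
must show that the chains $F_0(\tau^nM) \subseteq F_1(\tau^nM)
\subseteq \cdots$ stabilize at a stage independent of $n \ge 0$. Let
$\ZZ\Delta$ be the component of $M$. By Theorem \ref{shape}, there
are two cases.

Suppose first that $\Delta$ is Euclidean, and let $X$ be the sum of
the modules on a section containing $M$. Starting from this section,
choose irreducible maps such that all meshes are Auslander-Reiten
triangles. Then $(-,N)$ becomes a module over the mesh category of
$\ZZ\Delta$. Equivalently, $\bigoplus_{n \in \ZZ}(\tau^nX,N)$ is a
graded module over the preprojective algebra $\Pi$ of $k\Delta$. Its
submodule $\bigoplus_{n \ge 0}(\tau^nX,N)$ is finitely generated.
Indeed, a map to $N$ from an indecomposable module which is not a
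summand of $N$ factors through the left almost split map. Since $\Pi$
is Noetherian by \cite{BGL}, the chain of submodules
$\bigoplus_{n \ge 0} F_s(\tau^nX)$ stabilizes.

Now suppose that $\Delta$ is $A_{\infty}^{\infty}$ or $D_{\infty}$,
and use the grid from Lemma \ref{choice}. Let $M$ be a summand of
$M_{a,b}$, put $X_n = M_{a-n,b-n}$, and choose $n_0 \ge 0$ greater
than $a$ and $b$. By Lemma \ref{acc}, there is an $s_0$ such that
$F_s$ and $F_{s_0}$ agree on the tubes $\Omega\T$ and $\Omega\T'$ for
all $s \ge s_0$. Complete $f_{s_0}$ to a triangle
$$Y_{s_0} \to N \xrightarrow{c} N' \to \Sigma Y_{s_0}.$$
Make $\bigoplus_{n \ge n_0}(X_n,N')$ a module over the polynomial
ring $k[z]$, by letting $z$ act as composition with $yx$. For
$s \ge s_0$, composition with $c$ identifies
$$G_s = \bigoplus_{n \ge n_0} F_s(X_n)/F_{s_0}(X_n)$$
with a $k[z]$-submodule.

Let $g \in F_s(X_n)$, and let $w \colon Z \to X_n$ be a map with $Z$
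in $\Omega\T \cup \Omega\T'$. Then $gw \in F_s(Z) = F_{s_0}(Z)$, and
so $cgw=0$. By Corollary \ref{divisible}, the map $cg$ factors
through $(yx)^{n-n_0} \colon X_n \to X_{n_0}$. Hence every $G_s$ is
contained in the $k[z]$-submodule generated by the finite dimensional
space $(X_{n_0},N')$. This submodule is Noetherian, so the chain of
the $G_s$ stabilizes. The finitely many chains $F_s(X_n)$ with
$0 \le n < n_0$ also stabilize, and the proof is complete.
\end{proof}

The twist by the Nakayama functor can be removed whenever some power
of $\nu$ fixes $M$. This is the case for all semisimple modules, and
for all modules over a symmetric algebra.

\begin{corollary}\label{ext}
Let $\La$ be a tame selfinjective algebra, and suppose that
$\nu^rM \simeq M$ for some $r \ge 1$. Then $\Ext_{\La}^*(M,M)$ is a
finitely generated $k$-algebra which is left and right Noetherian.
For every module $N$, both $\Ext_{\La}^*(M,N)$ and
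$\Ext_{\La}^*(N,M)$ are finitely generated over it.
\end{corollary}

\begin{proof}
Let $B$ be a graded submodule of $\Ext_{\La}^*(M,N)$, and let
$1 \le i \le 2r$. As $\Omega^{i+2rn}M \simeq \tau^{rn}\Omega^iM$, we
may view the spaces $B_{i+2rn}$ inside $A(\Omega^iM,N)$. By Theorem
\ref{main}, they generate a finitely generated submodule. Hence there
is an $n_0$ such that, for $n>n_0$, the space $B_{i+2rn}$ is spanned
by composites
$$\Omega^{i+2rn}M \to \Omega^{i+2rm}M \to N$$
with $m \le n_0$ and with the second map in $B$. These are Yoneda
products with elements of $\Ext_{\La}^*(M,M)$, so $B$ is finitely
generated. Thus $\Ext_{\La}^*(M,N)$ is a Noetherian right module. The
left module statement follows by duality, since $\La^{\mathrm{op}}$
is also tame. Finally, a Noetherian nonnegatively graded algebra
which is finite dimensional in degree zero is finitely generated.
\end{proof}

In particular, a selfinjective algebra is wild as soon as the
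$\Ext$-algebra of one of its semisimple modules fails to be
Noetherian. Taking for $M$ the unit object, we also obtain the tame
case of the conjecture of Etingof and Ostrik (cf.\ \cite{EO}), since
a finite tensor category is the module category of a selfinjective
algebra.

\begin{corollary}\label{hopf}
Suppose the principal block of a finite tensor category over $k$ is
tame. Then its cohomology ring $\Ext^*(\mathbf{1},\mathbf{1})$ is
finitely generated, and $\Ext^*(\mathbf{1},N)$ is a finitely
generated module over it for every object $N$.
\end{corollary}

Our analysis of the components also gives the precise growth of
resolutions. The following result contains the bound on complexity
stated in \cite{Rickard}, and shows that the finite generation
hypothesis in \cite[Theorem 4.1]{BS} is not needed.

\begin{corollary}\label{rational}
Let $\La$ be a tame selfinjective algebra, and let
$\cdots \to P_1 \to P_0$ be the minimal projective resolution of a
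module. Then $(1-t^p)^2 \sum_{n \ge 0} \ell(P_n)t^n$ is a polynomial
for some $p \ge 1$.
\end{corollary}

\begin{proof}
By duality, we may consider the minimal injective resolution of an
indecomposable nonprojective module $M$. The multiplicities in degree
$2n$ are the numbers $[S,\Sigma^{2n}M] = [\nu^{-n}S,\tau^{-n}M]$ for
$S$ simple, and the odd degrees are obtained by replacing $M$ with
$\Sigma M$. They grow at most linearly by Proposition \ref{linear}.
It therefore suffices to show that $\sum_{n \ge 0} [S,\tau^{-n}M]t^n$
is rational, with poles only at roots of unity.

This is clear if $S$ or $M$ is periodic, so assume that neither is.
In a Euclidean component, the values of $[S,-]$ on successive
sections are eventually related by the Coxeter transformation, whose
eigenvalues are roots of unity. In the other cases, let $C$ be the
cone of an outward map in column $0$. Lemma \ref{injective} for
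$\Gamma$ and $\Sigma\Gamma$ gives
$$[S,M_{i+1,j}] - [S,M_{i,j}] = [S,\tau^{-i}C]$$
for $i \gg 0$ and some $j$, and then for all $j$ by additivity. The
right side is periodic in $i$. The same holds with the two indices
interchanged, so $[S,\tau^{-n}M_{a,b}]$ has eventually periodic
differences. The tips of $D_{\infty}$ are then covered by their
Auslander-Reiten triangles.
\end{proof}

Our last example shows that neither the twist in Theorem \ref{main}
nor the noncommutativity in Corollary \ref{ext} can be avoided.

\begin{example}
Let $\La = k \langle x,y \rangle / (x^2, xy-qyx, y^2)$, where
$q \in k$ is nonzero and not a root of unity. This algebra is
selfinjective and special biserial, hence tame. The algebra
$\Ext_{\La}^*(k,k)$ is a quantum plane with center $k$. It is
Noetherian, in accordance with Corollary \ref{ext}, but it is not
finite over its center.

Now let $M = \La / \La(x+y)$. Then $\Ext_{\La}^n(M,M) = 0$ for
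$n \ge 2$ (cf.\ \cite{Schulz}), whereas $\Ext_{\La}^n(M,k) \neq 0$
for all $n$. Thus the conclusion of Corollary \ref{ext} fails for
this module, whose $\nu$-orbit is infinite. On the other hand
$\tau M \simeq M$, so $A(M,N)$ is finitely generated over a
polynomial ring in one variable for every $N$.
\end{example}

\end{document}
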